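\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}
\newcommand{\sT}{\mathsf T}\newcommand{\sS}{\mathsf S}\newcommand{\sL}{\mathsf L}
\newcommand{\sr}{\mathsf r}\newcommand{\sn}{\mathsf n}\newcommand{\ot}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\esc}{esc}\DeclareMathOperator{\cost}{cost}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}

\title{Tensor Decompositions of the II$_1$ Factors of Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
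Let $\Gamma$ be a group with trivial amenable radical which is either a discrete subgroup of $GL_d(\mathbb R)$ or a finitely generated linear group over a global field. We prove that every tensor decomposition of $L(\Gamma)$ into II$_1$ factors comes from a direct product decomposition of $\Gamma$. Consequently $L(\Gamma)$ has a unique prime factorization, and every Zariski dense discrete subgroup of a centerless simple Lie group has a prime von Neumann algebra, whatever its covolume. The proof resembles the induction along a normal series that de Santiago and Pant used for poly-hyperbolic groups. The analogue of the series is given by successive degenerations of a linear group to Levi subgroups.
\end{abstract}
\maketitle

\section{Introduction}

A II$_1$ factor is \emph{prime} if it is not a tensor product of two II$_1$ factors. A direct product decomposition of an icc group $\Gamma$ splits the factor $L(\Gamma)$, and it is a basic problem to decide when there are no other splittings. The first prime factors, found by Popa \cite{Po83}, were non-separable. Ge then proved primeness for the free group factors \cite{Ge98}, and Ozawa for the factors of all icc hyperbolic groups \cite{Oz04}. Ozawa and Popa obtained unique prime factorization for products of such groups \cite{OP04}. Later results cover, among others, groups with positive first $\ell^2$-Betti number \cite{Pe09}, central quotients of surface braid groups \cite{CKP14}, and relatively hyperbolic groups with exact peripheral subgroups \cite{CTY26}.

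\subsection{Statement of the main results}

Drimbe, Hoff and Ioana described \emph{all} tensor decompositions of $L(\Gamma)$ when $\Gamma$ is measure equivalent to a product of hyperbolic groups \cite{DHI16}. The same was done for classes of amalgamated free products in \cite{CdSS17}, and for poly-hyperbolic groups by de Santiago and Pant \cite{dSP18}. Each of these theorems starts from some form of negative curvature.

A linear group need not have any. Boutonnet, Ioana and Peterson used flag varieties to exclude weakly compact Cartan subalgebras from $L(SL_d(\mathbb Z))$ \cite{BIP21}. The recent preprint \cite{OAI26} describes the bifinite correspondences of the factors of property (T) lattices, reducible ones included, and this bears on their tensor decompositions. To our knowledge the problem has remained open for linear groups in general, and already for Zariski dense subgroups of infinite index in $SL_d(\mathbb Z)$. We solve it for the following class.

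Let $\cL$ be the class of non-trivial groups with trivial amenable radical that are isomorphic to
\begin{enumerate}
\item[(a)] a discrete subgroup of $GL_d(\mathbb R)$ for some $d$, or
\item[(b)] a finitely generated subgroup of $GL_d(\mathbb K)$ for some $d$ and some global field $\mathbb K$.
\end{enumerate}
For instance, $\cL$ contains every non-trivial subgroup of $GL_d(\mathbb Z)$ with trivial amenable radical, finitely generated or not.

\begin{main}\label{A}
Let $\Gamma\in\cL$ and suppose $L(\Gamma)=P\ot Q$ for II$_1$ factors $P,Q$. Then there are a decomposition $\Gamma=\Gamma_1\times\Gamma_2$, a scalar $t>0$ and a unitary $u\in L(\Gamma)$ such that, under the usual identification $L(\Gamma)=P^t\ot Q^{1/t}$,
\[P^t=uL(\Gamma_1)u^*\qquad\text{and}\qquad Q^{1/t}=uL(\Gamma_2)u^*.\]
\end{main}

Thus $L(\Gamma)$ is prime exactly when $\Gamma$ is directly indecomposable. Some hypothesis on the radical is needed. The icc group $\mathbb Z^2\rtimes\mathbb Z<SL_3(\mathbb Z)$ defined by a hyperbolic matrix is indecomposable, but its factor is hyperfinite.

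\begin{main}\label{B}
Let $G$ be a connected non-compact simple Lie group with trivial center. Then $L(\Gamma)$ is prime for every Zariski dense discrete subgroup $\Gamma<G$.
\end{main}

\begin{main}\label{C}
Every $\Gamma\in\cL$ is a product $\Gamma_1\times\cdots\times\Gamma_n$ of groups whose factors $L(\Gamma_i)$ are prime. If $L(\Gamma)=P_1\ot\cdots\ot P_r$ for II$_1$ factors $P_j$, there is a partition $S_1,\dots,S_r$ of $\{1,\dots,n\}$ such that $P_j=L(\prod_{i\in S_j}\Gamma_i)$ for all $j$, up to amplification and unitary conjugacy.
\end{main}

\subsection{Comments on the Proof}

The strategy of \cite{dSP18}, which builds on \cite{CKP14,CdSS15}, is to fix a normal series of minimal length and to apply the comultiplication along its top quotient. Of two commuting algebras, one must drop to the next term of the series. The length is therefore shared between the two tensor factors, and at the end the commuting algebras are converted into commuting subgroups.

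A linear group may have no useful normal series, but our argument has an analogous filtration. Let $M=L(\Gamma)=P\ot Q$. When unitaries of $Q$ tend to infinity in $GL_d$, they leave behind a flag. The algebra $P$ then acts on the successive quotients of this flag, which we call \emph{blocks}. The blocks play the part of the layers of the series, and a weighted count of them, the \emph{cost}, plays the part of its length.

If $P$ and $Q$ are both unbounded on a block, we let them act on separate copies of it through the map $M\to M\ot M$, $pq\mapsto p\otimes q$. Each copy is then broken up by the other algebra, and the cost goes down. Pulling back by the comultiplication $\Delta$ does not raise the cost. So when the cost is almost minimal, $\Delta(P)$ and $\Delta(Q)$ almost divide the blocks between them. This forces $\Delta(P)\prec M\ot P$, and the results of \cite{Io11,DHI16} finish the proof.

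The main analytic point is Lemma \ref{lem:UI}. It shows that functionals which do not escape to infinity in a block are uniformly integrable. This takes the place of weak amenability, which groups in $\cL$ need not have.

Several ingredients are borrowed. Central states on boundary crossed products come from \cite{BC15,BIP21}, and the normal corner of a bidual from \cite{DKEP23}. Partial flips were applied to tensor decompositions by Isono and Marrakchi \cite{IM19}. Lemma \ref{lem:proper} is a version of Furstenberg's lemma on projective measures \cite{Fu63}.

\section{Preliminaries}

We write $u_g$ for the canonical unitaries of a group von Neumann algebra, $\tau$ for its trace, and $\hat x(g)=\tau(xu_g^*)$. The comultiplication is $\Delta(u_g)=u_g\otimes u_g$. Crossed products of C$^*$-algebras are full unless marked otherwise. We fix a free ultrafilter $\omega$ on $\mathbb N$, and write $\psi\Phi$ for the composition of a functional $\psi$ with a map $\Phi$.

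\subsection{Central functionals}

Let $B\subset\cN$ be a unital inclusion of von Neumann algebras. A functional $\rho$ on $\cN$ is \emph{$B$-central} if $\rho(xy)=\rho(yx)$ for $x\in B$, $y\in\cN$. For positive normal $\rho$, it suffices to check this on a group of unitaries generating $B$.

Let $z(B,\cN)$ be the supremum of the supports of the positive normal $B$-central functionals. If all these functionals vanish on a positive contraction $y$, then $y\le 1-z(B,\cN)$.

\begin{lemma}\label{lem:central}
Put $z=z(B,\cN)$.
\begin{enumerate}
\item $z$ lies in the center of $B'\cap\cN$.
\item There is a faithful normal conditional expectation $E$ of $z\cN z$ onto $B'\cap z\cN z$ which is a pointwise $\sigma$-weak limit of convex combinations of the maps $\Ad v$, $v\in\cU(B)$. If $B$ is a II$_1$ factor, then $B$ and $B'\cap z\cN z$ generate their tensor product, on which $E=\tau\otimes\mathrm{id}$.
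\item For positive $\psi,\Theta\in\cN_*$ there are $v_n\in\cU(B)$ and projections $y_n\le1-z$ with
\[\Theta(y_n)\to0,\qquad \psi(v_n^*y_nv_n)\to\psi(1-z).\]
One sequence $(v_n)$ can be chosen for finitely many triples $(\cN,\psi,\Theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The supports in question commute with $B$, and they are permuted by the unitaries of $B'\cap\cN$. This gives (1). Part (2) is the Kov\'acs--Sz\H{u}cs theorem \cite{KS66}. The splitting holds because $\rho(xy)=\tau(x)\rho(y)$ when $\rho$ is $B$-central, $x\in B$ and $y\in B'\cap\cN$.

For (3) we may cut by $1-z$ and assume $z=0$. The action $\xi\mapsto v\xi v^*$ of $\cU(B)$ on $L^2(\cN)$ then has no non-zero fixed vector. So $0$ lies in the closed convex hull of the orbit of $\psi^{1/2}$. The numbers $\langle v\psi^{1/2}v^*,\Theta^{1/2}\rangle$ are non-negative, so they tend to $0$ along some sequence $(v_n)$. By the Powers--St{\o}rmer inequality,
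\[\|\psi(v_n^*\cdot v_n)-\Theta\|\to\psi(1)+\Theta(1).\]
Let $y_n$ be the support of the positive part of this difference. For finitely many triples, pass to their direct sum.
\end{proof}

A \emph{channel over $B$} is a map $\sT(y)=\sum_ib_i^*yb_i$ with coefficients $b_i\in B$ satisfying $\sum b_i^*b_i=\sum b_ib_i^*=1$. Channels are closed under composition and convex combination. They fix every normal $B$-central functional.

\section{Popa's intertwining techniques}

For subalgebras $A,B$ of a tracial von Neumann algebra $M$, we write $A\prec_MB$ if there are projections $p\in A$, $r\in B$, a $*$-homomorphism $\phi:pAp\to rBr$ and a non-zero partial isometry $w\in rMp$ with $\phi(x)w=wx$ for all $x\in pAp$. By Popa's theorem \cite{Po06}, this fails if and only if there are $v_n\in\cU(A)$ with $\|E_B(xv_ny)\|_2\to0$ for all $x,y\in M$.

We write $A\prec^s_MB$ if $Ap'\prec_MB$ for every non-zero projection $p'\in A'\cap M$. This follows from $A\prec_MB$ when the normalizer of $A$ has trivial relative commutant \cite[Lemma 2.4]{DHI16}.

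\begin{thrm}[{\cite[Theorems 4.1 and 6.1]{DHI16}}; part (1) is based on \cite{Io11}]\label{thm:DHI}
Let $\Gamma$ be a countable icc group and $M=L(\Gamma)=P\ot Q$.
\begin{enumerate}
\item If $\Delta(P)\prec_{M\ot M}M\ot P$, there is a decreasing sequence of subgroups $\Omega_j<\Gamma$ with $P\prec_ML(\Omega_j)$ for all $j$ and $Q\prec_ML(\bigcup_jC_\Gamma(\Omega_j))$.
\item Suppose that subgroups $\Sigma_1,\Sigma_2<\Gamma$ satisfy $P\prec^s_ML(\Sigma_1)\prec_M^sP$ and $Q\prec^s_ML(\Sigma_2)\prec^s_MQ$. Then the conclusion of Theorem \ref{A} holds.
\end{enumerate}
\end{thrm}

\begin{prop}\label{prop:reduction}
Let $\Gamma$ be a countable icc linear group and $M=L(\Gamma)=P\ot Q$. If $\Delta(P)\prec_{M\ot M}M\ot P$, then the conclusion of Theorem \ref{A} holds.
\end{prop}
\begin{proof}
The centralizer in $\Gamma$ of any subset is the intersection of $\Gamma$ with the linear span of that centralizer. Hence chains of centralizers have bounded length, and no centralizer properly contains one of its conjugates.

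By Theorem \ref{thm:DHI}(1) there is therefore a subgroup $\Omega$ with $P\prec L(\Omega)$ and $Q\prec L(C_\Gamma(\Omega))$. Choose centralizers $\Sigma_1\subset C_\Gamma(C_\Gamma(\Omega))$ and $\Sigma_2\subset C_\Gamma(\Omega)$ which are minimal subject to $P\prec L(\Sigma_1)$ and $Q\prec L(\Sigma_2)$. These two groups commute.

We claim that the normalizer $\Gamma'$ of $\Sigma_1$ has finite index. Take $p,r,\phi,w$ witnessing $P\prec L(\Sigma_1)$, with $r$ the support of $E_{L(\Sigma_1)}(ww^*)$, and put $P_0=\phi(pPp)$.

Let $g\notin\Gamma'$. Then $\Sigma_1\cap g\Sigma_1g^{-1}$ is a centralizer properly contained in $\Sigma_1$. By minimality and \cite[Remark 3.8]{Va08}, $P_0$ does not intertwine into its group algebra inside $L(\Sigma_1)$. Unitaries $x_n\in P_0$ witnessing this satisfy $\langle x_n\xi x_n^*,\eta\rangle\to0$ for all $\xi,\eta\in\ell^2(\Sigma_1g\Sigma_1)$. It follows that $P_0'\cap rMr\subset L(\Gamma')$.

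Now $w^*w=pq$ for a projection $q\in Q$. So $wMw^*$ is generated by $P_0ww^*$ and by elements of $P_0'\cap rMr$, and it lies in $L(\Gamma')$. Thus $M\prec L(\Gamma')$, which proves the claim. The same argument applies to $\Sigma_2$.

Passing to relative commutants \cite[Lemma 3.5]{Va08} gives $L(\Sigma_2)\prec Q$ and $L(\Sigma_1)\prec P$. Finite index subgroups of an icc group have trivial relative commutant in $M$, so all four intertwinings are strong. Apply Theorem \ref{thm:DHI}(2).
\end{proof}

\section{Linear Groups and Their Degenerations}

A representation is \emph{strongly irreducible} if no finite union of proper non-zero subspaces is invariant.

\begin{lemma}\label{lem:groups}
Every $\Gamma\in\cL$ is icc, and is a discrete subgroup of a finite product $H=\prod_vGL_d(k_v)$ with $k_v$ local fields. Moreover, $\Gamma$ has a finite index subgroup $\Gamma_0$ with the following property. Every sequence of distinct elements of $\Gamma_0$ is unbounded in $PGL(U)$, for some finite dimensional strongly irreducible representation $U$ of $\Gamma_0$ over a local field.
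\end{lemma}
\begin{proof}
The elements with finite conjugacy class form an amenable normal subgroup, so $\Gamma$ is icc. Let $\Gamma_0$ be the intersection of $\Gamma$ with the identity component of its Zariski closure. It is normal of finite index, so it also has trivial amenable radical.

Let $U_i$ be the composition factors of the given representation of $\Gamma_0$. They are strongly irreducible, by Zariski connectedness. The map $\pi:\Gamma_0\to\prod PGL(U_i)$ has solvable kernel, so it is injective.

In case (a), $\pi$ is the restriction of a quotient map of a parabolic subgroup with solvable kernel. By Auslander's theorem \cite[Theorem 8.24]{Ra72}, the identity component of $\overline{\pi(\Gamma_0)}$ is solvable. It meets $\pi(\Gamma_0)$ in a dense subgroup, which is solvable and normal, hence trivial. So $\pi(\Gamma_0)$ is discrete.

In case (b), enlarge $\mathbb K$ so that the $U_i$ are absolutely irreducible. All the matrices involved have entries in a ring of $S$-integers, which is discrete in $\prod_{v\in S}\mathbb K_v$. Take $H=\prod_{v\in S}GL_d(\mathbb K_v)$ and the representations $U_i\otimes\mathbb K_v$.
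\end{proof}

From now on we fix $\Gamma<H$ as in this lemma.

\subsection{Complete collineations}

Let $k$ be a local field. Give $V=k^d$ its standard norm, which is Euclidean, Hermitian, or the maximum norm. Let $K<G=GL(V)$ be its isometry group. Let $\overline G$ be the closure of
\[\{([\wedge^jg])_{j=0}^d:g\in G\}\quad\text{in}\quad\prod_j\mathbb P(\mathrm{End}(\wedge^jV)).\]
This is the classical space of complete collineations; see \cite{DCP83}. Left and right translations extend to it.

Call $j$ a \emph{break} of $x\in\overline G$ if $x_j$ has rank one. The image of $x_j$ is then $\wedge^jV_j(x)$ for a subspace $V_j(x)$. These subspaces form a flag, which right translations do not change. The indices $0$ and $d$ are always breaks.

Let $X_I$ be the \emph{stratum} of points whose set of breaks is $I$. Let $L_I$ be the corresponding block diagonal subgroup, and $N_I^\pm$ the upper and lower block unipotent subgroups. Let $x_I$ be the limit of central elements of $L_I$ for which the ratio of each diagonal block to the next tends to infinity. The Cartan decomposition and direct computation give
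\begin{equation}\label{eq:strata}
X_I=Gx_IK,\qquad\overline{X_I}=\bigcup_{I'\supset I}X_{I'},\qquad n^+x_I=x_I=x_In^-,\qquad lx_I=x_Il
\end{equation}
for $n^\pm\in N_I^\pm$ and $l\in L_I$.

A \emph{block} is an interval $C=[a,b]\subset[0,d]$ of length $|C|=b-a\ge2$. Let $X_C$ be the set of points for which $a$ and $b$ are consecutive breaks. We call $C$ a block of $I$ if $X_I\subset X_C$.

Let $q_j(x)$ be the homothety class of the seminorm $\xi\mapsto\|\xi\circ x_j\|$ on $(\wedge^jV)^*$, and put $q_C=(q_j)_{a\le j\le b}$. This is a continuous map from $\overline G$ to a compact space. It is left equivariant and right $K$-invariant. The value $q_C(x)$ determines whether $x\in X_C$. If so, it records exactly the pair $V_a(x)\subset V_b(x)$ and the homothety class of a norm on $V_b(x)/V_a(x)$.

We apply these definitions factor by factor to $H^m$, $m\ge0$, and keep the same notation. So $\overline H{}^m$ and $K$ are products, a stratum is a product of strata, and a block belongs to one factor.

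\begin{defn}
A \emph{window} is a diagram $X\xrightarrow{q}Z\xrightarrow{p}F$ of one of two kinds:
\begin{enumerate}
\item $X=X_I$, $Z=X_I/K$, and $F$ is the variety of flags of type $I$;
\item $X=X_C$, $q=q_C$, $Z=q_C(X_C)$, and $F$ is the variety of pairs $V_a\subset V_b$.
\end{enumerate}
\end{defn}

In both cases $X$ is locally closed and invariant under both translations. The map $q$ is proper, $p\circ q$ is right invariant, and $Z$ is a single left orbit. The fibers of $p$ are products of spaces $GL_r(k)/k^\times K$. The stabilizer of a point of $F$ acts on its fiber through the unimodular groups $PGL_r(k)$. Integration along the fibers is therefore a positive left equivariant map $J:C_c(Z)\to C(F)$.

\begin{lemma}\label{lem:dom}
For every window and every non-negative $h\in C_c(H^m)$ there is $c>0$ such that
\[\int h(s)f(q(xs))\,ds\le c\,(Jf)(p(q(x)))\qquad(x\in X,\ 0\le f\in C_c(Z)).\]
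\end{lemma}
\begin{proof}
Enlarging $h$, we may assume that it is $K$-bi-invariant. By \eqref{eq:strata} and equivariance, it suffices to treat the finitely many points $x=x_I\in X$.

Write $s=n^-lk$ in Iwasawa coordinates. Then $q(x_Is)=l\,q(x_I)$. So the integral equals $\int_{L_I}h'(l)f(l\,q(x_I))\,dl$ for some $h'\in C_c(L_I)$ independent of $f$. The group $L_I$ acts transitively on the fiber through $q(x_I)$ and preserves its measure. The image of $h'(l)\,dl$ thus has bounded density on that fiber.
\end{proof}

\subsection{Amenability}

Put $Y=\overline H/K$. It is a finite union of locally closed $H$-orbits $H/R$, with each $R$ compact-by-solvable. The algebra $C_0(H/R)\rtimes\Gamma$ is Morita equivalent to $C_0(\Gamma\backslash H)\rtimes R$ \cite{Gr78}, so it is nuclear. Nuclearity passes to extensions and tensor products. Hence $C(Y^m)\rtimes\Gamma^m$ is nuclear.

\begin{lemma}\label{lem:amen}
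Let $\sigma:L(\Gamma^m)\to\cN$ be a unital normal $*$-homomorphism. Suppose there is a ucp map $C(Y^m)\to\cN$ which is $\Gamma^m$-equivariant for the action $\Ad\sigma$. Let $\Sigma$ be a group with a unital $*$-homomorphism $C^*_r(\Sigma)\to L(\Gamma^m)$. Then for every compact $\Sigma$-space $Y'$ there is a $\Sigma$-equivariant ucp map $C(Y')\to\cN$.
\end{lemma}
\begin{proof}
The given map extends to a ucp map on $\mathcal R=C(Y^m)\rtimes\Gamma^m$, and then to a normal ucp map $\Phi$ on $\mathcal R^{**}$. Let $\sn\in\mathcal R^{**}$ be the image of the central support of the regular representation of $\Gamma^m$. The corner $\sn\mathcal R^{**}\sn$ is injective and contains $L(\Gamma^m)$, on which $\Phi=\sigma$.

Extend $C_r^*(\Sigma)\to\sn\mathcal R^{**}\sn$ to a ucp map on $C(Y')\rtimes_r\Sigma$, and compose with $\Phi$. The result is a $C_r^*(\Sigma)$-bimodule map.
\end{proof}

\section{Escape of Mass}

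\subsection{The boundary algebra}

Fix integers $m,l\ge0$. Put $\Lambda=\Gamma^m\times\Gamma^l$ and $N=L(\Lambda)$. Let $\Lambda$ act on $\overline H{}^m$ by left translation through $\Gamma^m$, and put $\cA=C(\overline H{}^m)\rtimes\Lambda$. Right translation gives an action $\sr$ of $H^m$ on $\cA$ which fixes $C^*(\Lambda)$.

The functionals $\psi\in\cA^*$ for which $s\mapsto\psi\sr_s$ is norm continuous form a closed $\cA$-invariant subspace. This subspace is the predual of a direct summand $\cM$ of $\cA^{**}$. Let $\sn\in\cM$ be the image of the central support of the regular representation of $\Lambda$. Set
\[\cN=\sn\cM\sn,\qquad \cD=\{y\in\cN:\sr_s(y)=y\text{ for all }s\in H^m\}.\]
Then $N\subset\cD\subset\cN$ are unital normal inclusions.

Bounded Borel functions on $\overline H{}^m$ define elements of $\cM$. The indicator $1_X$ of a left invariant Borel set is central. Functionals and maps on $\cN$ are applied to $y\in\cM$ through $\sn y\sn$. We write $\psi^X=\psi(1_X\,\cdot)$, and $\psi^C$ for $\psi^{X_C}$.

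For a block $C$, let $\cM_C\subset\cM$ be generated by $\Lambda$ and the continuous functions of $q_C$. For a window, let $\cM_Z$ and $\cM_F$ be the subalgebras of $1_X\cM$ generated by $\Lambda$ and the functions on $Z$, respectively on $F$. Their corners by $\sn$ are denoted $\cN_C$, $\cN_Z$ and $\cN_F$. We have $\cN_F\subset\cD$, and $\cN_{C'}\subset\cN_C$ when $C'\subset C$. For the two kinds of windows, $\cN_Z$ equals $1_X\cN^K$ and $1_X\cN_C$ respectively.

\begin{lemma}\label{lem:limit}
Let $(\sT_n)$ be channels over $N$. There is a normal unital positive map $\sL:\cN\to\cN$ such that
\[\psi\sL(a)=\lim_{n\to\omega}\psi\sT_n(a)\qquad(\psi\in\cN_*,\ a\in\cA).\]
It preserves $\cD$ and every $\cN_C$. It is a bimodule map over any subalgebra of $N$ which commutes with the coefficients of all the $\sT_n$.
\end{lemma}
\begin{proof}
The positive $\psi\in\cN_*$ with $\psi|_N\le c\tau$ for some $c$ span a dense subspace. For such $\psi$, the weak$^*$ limit of $\psi\sT_n$ in $\cA^*$ is bounded by $c\tau$ on $C^*(\Lambda)$. It is also continuous for $\sr$, since
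\[\|\psi\sT_n\sr_s-\psi\sT_n\|\le\|\psi\sr_s-\psi\|.\]
So it lies in $\cN_*$. We obtain a positive contraction of $\cN_*$, and we let $\sL$ be its adjoint.

This contraction commutes with $\sr$ and preserves the annihilator of $\cN_C$. Hence $\sL$ preserves $\cD$ and $\cN_C$.

Finally, let $w\in N$, and approximate it in $\|\cdot\|_2$ by elements of $C^*(\Lambda)$. The bound $\psi\sT_n|_N\le c\tau$ is uniform in $n$. So the Cauchy--Schwarz inequality gives $\psi\sL(wa)=\lim_\omega\psi\sT_n(wa)$ for $a\in\cA$. The bimodule property follows.
\end{proof}

Consider a window and a positive $\psi\in\cN_*$ supported on $X$. Then $\psi\sL$ is supported on $\overline X$. Choose $\chi_j\in C_c(Z)$ with $0\le\chi_j\uparrow1$. These define continuous functions on $\overline X$ which vanish off $X$. The \emph{escaping mass} of $\psi$ is
\begin{equation}\label{eq:esc}
\esc_X(\psi;\sT_\bullet)=\psi\sL(1-1_X)=\lim_j\lim_{n\to\omega}\psi\sT_n(1-\chi_j).
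\end{equation}
Since $\sL(1_X)\in\cD$, \emph{the escaping mass depends only on the restriction $\psi|_\cD$}.

\subsection{Uniform integrability}

Let $B\subset N$ be a von Neumann subalgebra. Call $\psi$ \emph{$B$-tame} if its restriction to $\cN_F$ is majorized by a normal $B$-central functional. This holds whenever $\psi|_\cD$ is $B$-central.

\begin{lemma}\label{lem:UI}
Let $\psi$ be positive, supported on $X$, and $B$-tame. There is a positive normal functional $\Theta$ on $\cN_Z$ with the following property. For every sequence $(\sT_n)$ of channels over $B$ and every $\varepsilon>0$, there is $\delta>0$ such that
\[\lim_{n\to\omega}\psi\sT_n(y_n)\le\esc_X(\psi;\sT_\bullet)+\varepsilon\]
whenever $y_n\in\cN_Z$ are positive contractions with $\lim_\omega\Theta(y_n)\le\delta$.
\end{lemma}
\begin{proof}
Let $\phi$ be a $B$-central majorant of $\psi$ on $\cN_F$. Then $\psi\sT\le\phi$ on $\cN_F$ for every channel $\sT$ over $B$.

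Choose probability densities $h_j\in C_c(H^m)$ such that $R_j=\int h_j(s)\sr_s\,ds$ satisfies $\|\psi R_j-\psi\|\le1/j$. Let $c_j$ be the constant that Lemma \ref{lem:dom} gives for $h_j$.

For a finite sum $y=\sum f_gu_g$ with $f_g\in C_c(Z)$, put $J(y)=\sum J(f_g)u_g$. The map $c_jJ-R_j$ is positive and equivariant on $C_c(Z)$, and $y^*y=\sum u_g^*\overline{f_g}f_{g'}u_{g'}$. Therefore
\[0\le R_j(y^*y)\le c_jJ(y^*y).\]
As $R_j$ commutes with $\sT$, this gives
\[\psi R_j\sT(y^*y)\le c_j\,\phi(J(y^*y)).\]

The formula $\Theta_j(y)=c_j\phi(J(\chi_jy\chi_j))$ defines a positive functional on the algebraic crossed product of $C_0(Z)+\mathbb C$. That algebra is spanned by unitaries, so $\Theta_j$ is bounded for the full C$^*$-norm. Extend $\Theta_j$ normally to $(C_0(Z)\rtimes\Lambda)^{**}$, and restrict it to the direct summand $\cM_Z$. For $0\le y\le1$ in $\cM_Z$ we obtain
\[\psi\sT(\chi_jy\chi_j)\le\Theta_j(y)+1/j.\]
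The triangle inequality then gives
\[\psi\sT(y)^{1/2}\le(\Theta_j(y)+1/j)^{1/2}+\psi\sT(1-\chi_j)^{1/2}.\]

Let $\Theta=\sum t_j\Theta_j$, with $t_j>0$ small enough for convergence. Given $(\sT_n)$ and $\varepsilon$, first choose $j$ large, using \eqref{eq:esc}. Then choose $\delta$ small compared with $t_j$.
\end{proof}

Write $z_C^B=z(B,\cN_C)$. The next lemma identifies this projection as the part on which $B$ is bounded in the block $C$.

\begin{lemma}\label{lem:dich}
Let $B\subset N$ be a von Neumann subalgebra.
\begin{enumerate}
\item For channels over $B$ we have $\sL(1_{X_C})\ge1_{X_C}z_C^B$.
\item For channels over $B'\cap N$ we have $\sL(z_C^B)\ge z_C^B$.
\item For each block $C$, let $\psi_C$ be a $B$-tame positive functional supported on $X_C$. There are $v_n\in\cU(B)$ with $\esc_{X_C}(\psi_C;\Ad v_\bullet^*)\ge\psi_C(1-z_C^B)$ for all $C$.
\item $1_{X_C}z_C^B\in\cD$. Also $z_C^B\le z_{C'}^B$ whenever $C'\subset C$.
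\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho$ be a positive normal $B$-central functional on $\cN_C$.

In (1) we have $\rho\sL=\rho$. So $\rho\sL(1-1_{X_C})=0$ whenever $\rho$ is supported on $X_C$. In (2) the functional $\rho\sL$ is again $B$-central, so $\rho\sL(1-z_C^B)=0$. Both assertions follow.

For (3), let $\Theta_C$ be the functional that Lemma \ref{lem:UI} attaches to $\psi_C$. Apply Lemma \ref{lem:central}(3) to the triples $(1_{X_C}\cN_C,\psi_C,\Theta_C)$. Insert the resulting projections $y_n$ in Lemma \ref{lem:UI}.

For (4), put $z=1_{X_C}z_C^B$. Let $\psi\in\cN_*$ be positive, and suppose that $\psi|_{\cN_C}$ is majorized by some $\rho$ as above which is supported on $X_C$. The functional $\psi\sr_s$ agrees with $\psi$ on $\cD$. So it is $B$-tame, and by (1) it has no escaping mass along any channels over $B$. By (3), $\psi\sr_s(1-z)=0$.

The supports of these $\psi$ have supremum $z$. Indeed, in any normal representation, the $\rho$-bounded vectors are dense in the range of the support of $\rho$. Thus $\sr_s(z)\ge z$ for all $s$, and so $z\in\cD$. The last assertion holds because $B$-central functionals on $\cN_C$ restrict to $B$-central functionals on $\cN_{C'}$.
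\end{proof}

\subsection{Products}\label{sec:prod}

Use subscripts $1,2$ for the algebras attached to $(m_1,l_1)$ and $(m_2,l_2)$. Use no subscript for those attached to $(m_1+m_2,l_1+l_2)$. Then $\cA=\cA_1\otimes_{\max}\cA_2$, and we have the following two facts.

First, there are commuting normal $*$-homomorphisms $j_i:\cM_i\to\cM$ with $\sn\le j_i(\sn_i)$. The projection $\sn$ commutes with the group unitaries.

Second, $\cA\to\cM_1\ot\cM_2$ extends to a normal surjection on $\cM$ which takes $\sn$ to $\sn_1\otimes\sn_2$. So $\cN_1\ot\cN_2$ is a direct summand of $\cN$, and we regard product functionals as functionals on $\cN$. The quotient map sends $\cD$ into $\cD_1\ot\cD_2$. For a block $C$ of the first factor, it sends $\cN_C$ onto $\cN_{1,C}\ot N_2$, and it is compatible with the projections $z(B,\cdot)$.

When $(m,l)=(0,1)$ we have $\cN=\cD=L(\Gamma)$.

\section{Proof of the Main Theorem}

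Let $M=L(\Gamma)=P\ot Q$ be as in Theorem \ref{A}.

\begin{defn}
A \emph{model} consists of integers $m,l$, a unital normal embedding $\theta:M\to N=L(\Gamma^{m+l})$ and a normal state $\psi$ on $\cN$, such that:
\begin{enumerate}
\item[(M1)] $\psi|_\cD$ is $\theta(M)$-central;
\item[(M2)] there is a ucp map $C(Y)\to\cN$ which is $\Gamma$-equivariant for the action $\Ad\theta(u_g)$.
\end{enumerate}
\end{defn}

For $B\in\{M,P,Q\}$ we abbreviate $z_C^{\theta(B)}$ to $z_C^B$. By Lemma \ref{lem:central}(1), $z_C^P$ and $z_C^Q$ commute with $\theta(M)$ and with each other. Clearly $z_C^M\le z_C^Pz_C^Q$. Define
\[\cost(\theta,\psi)=\sum_C3^{|C|}\,\psi^C(1-z_C^M),\qquad
\beta(\theta,\psi)=\sum_C\psi^C\big((1-z_C^P)(1-z_C^Q)\big).\]
Thus $\beta$ measures the blocks on which $P$ and $Q$ are both unbounded.

Models exist. Take $(m,l)=(1,0)$ and $\theta=\mathrm{id}$. The natural map $\cA\to L^\infty(H)\rtimes\Gamma$ extends normally to $\cM$ and sends $\sn$ to $1$. It sends $\cD$ into the fixed points of right translation, that is, into $M$. Let $\psi$ be a normal state of $L^\infty(H)$ composed with the canonical expectation. It restricts to $\tau$ on $M$, so (M1) holds. For (M2), use $f\mapsto\sn f\sn$.

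We first show that every model detects all divergent sequences in $\Gamma$.

\begin{lemma}\label{lem:proper}
Let $(\theta,\psi)$ be a model and $X$ a stratum. For every $f\in C_c(X/K)$, the function $g\mapsto\psi^X(\theta(u_g)^*f\theta(u_g))$ vanishes at infinity on $\Gamma$.
\end{lemma}
\begin{proof}
Suppose not. Then there are distinct $g_n\in\Gamma$ and $c>0$ such that, along $\Ad\theta(u_{g_n})^*$ and along each of its subsequences, the escaping mass of $\psi^X$ is at most $\psi^X(1)-c$. By (M1), the same holds for the sequence $(g_ns)$, for every fixed $s\in\Gamma$. We may therefore assume that $g_n\in\Gamma_0$.

Take $U$ as in Lemma \ref{lem:groups}. After passing to a subsequence, scalar multiples of the $g_n$ converge to a non-zero singular operator $\pi$ on $U$. We may also assume that the subspaces $g_n^{-1}\pi(U)$ converge to a proper subspace $W$.

By (M2) and Lemma \ref{lem:amen}, there is a $\Gamma_0$-equivariant ucp map $\Phi:C(\mathbb P(U))\to\cN$. Averaging over the right action of $K$ and cutting by $1_X$, we may assume that $\Phi$ takes values in $\cN_Z$, where $Z=X/K$. Let $\nu=\psi^X\Phi$, a finite measure on $\mathbb P(U)$.

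Let $0\le\varphi\le1$ be continuous, with support disjoint from $S=\mathbb P(\ker\pi)\cup\mathbb P(W)$. For large $n$ the set $g_n(\operatorname{supp}\varphi)$ misses $\mathbb P(\pi(U))$. These sets also accumulate only on $\mathbb P(\pi(U))$. So $\varphi\circ g_n^{-1}\to0$ pointwise, and $y_n=\Phi(\varphi\circ g_n^{-1})\to0$ $\sigma$-weakly. For $s\in\Gamma_0$, Lemma \ref{lem:UI} gives
\[(s\nu)(\varphi)=\psi^X\big(\theta(u_{g_ns})^*y_n\theta(u_{g_ns})\big)\le\psi^X(1)-c.\]
Hence $(s\nu)(S)\ge c$ for every $s\in\Gamma_0$.

As $S$ is closed, the same bound holds on the closed convex hull of $\Gamma_0\nu$. This hull contains a stationary measure for a fully supported probability on $\Gamma_0$. By strong irreducibility, such a measure gives zero mass to every proper projective subspace \cite[Lemma 4.6]{BQ16}. This is a contradiction.
\end{proof}

There are two ways to produce a new model. The first uses the comultiplication.

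\begin{lemma}\label{lem:pull}
Let $(\theta,\psi)$ be a model. Put $\theta'=(\mathrm{id}\otimes\theta)\circ\Delta$ and $\psi'=\tau\otimes\psi$. Then $(\theta',\psi')$ is a model of type $(m,l+1)$, and $\cost(\theta',\psi')\le\cost(\theta,\psi)$.
\end{lemma}
\begin{proof}
We use Section \ref{sec:prod}. If a normal functional $\rho$ is $\theta(M)$-central, then $\tau\otimes\rho$ is invariant under conjugation by every $\theta'(u_g)=u_g\otimes\theta(u_g)$. So it is $\theta'(M)$-central.

Applied to $\psi|_\cD$, this gives (M1). Applied to functionals on $\cN_C$, it shows that the new projection $z_C^M$ dominates $1\otimes z_C^M$ in the summand $M\ot\cN$. This gives the inequality.

For (M2), compose the given map with the homomorphism $j$ into the new algebra, and compress by the new projection $\sn$. The range commutes with the added copy of $\Gamma$, so the resulting map is equivariant.
\end{proof}

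We call $(\theta',\psi')$ the \emph{pullback}. The second construction separates $P$ from $Q$.

\begin{prop}\label{prop:descent}
For every model $(\theta,\psi)$ there is a model of cost at most $\cost(\theta,\psi)-3\beta(\theta,\psi)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:dich}(3) to $B=\theta(Q)$ and the functionals $\psi^C$. Let $\sL$ be the limit map of the resulting sequence, and put $\psi_P=\psi\sL$. By Lemma \ref{lem:limit}, $\psi_P|_\cD$ is $\theta(P)$-central. Define $\psi_Q$ in the same way, with $P$ and $Q$ exchanged.

Let $\kappa:M\to M\ot M$ be the embedding given by $\kappa(pq)=p\otimes q$ for $p\in P$, $q\in Q$. Put
\[\tilde\theta=(\theta\otimes\theta)\circ\kappa,\qquad\tilde\psi=\psi_P\otimes\psi_Q.\]
Then (M1) holds for this pair.

For (M2), let $\Phi:C(Y)\to\cN$ be the given map. The formula
\[f\otimes f'\mapsto\sn\,j_1(\Phi(f))\,j_2(\Phi(f'))\,\sn\]
defines a ucp map on $C(Y^2)$ which is $\Gamma^2$-equivariant for $\sigma=\theta\otimes\theta$. Apply Lemma \ref{lem:amen} with $\Sigma=\Gamma$, embedded through $\kappa$. So $(\tilde\theta,\tilde\psi)$ is a model of type $(2m,2l)$.

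If $\rho$ is $\theta(P)$-central on $\cN_C$, then $\rho\otimes\tau$ is $\tilde\theta(M)$-central on $\cN_C\ot N$. The symmetric statement holds for the second copy. Hence $\cost(\tilde\theta,\tilde\psi)\le c_P+c_Q$, where
\[c_P=\sum_{C'}3^{|C'|}\,\psi_P\big(1_{X_{C'}}(1-z_{C'}^P)\big)\]
and $c_Q$ is defined symmetrically.

To estimate $c_P$, fix a block $C$ and put
\[w=\psi^C(1),\qquad x_P=\psi^C(z_C^P),\qquad x_Q=\psi^C(z_C^Q),\qquad x=\psi^C(z_C^Pz_C^Q).\]
Lemma \ref{lem:dich}(2) gives
\begin{equation}\label{eq:one}
\psi^C\sL(1-z_C^P)\le w-x_P.
\end{equation}
By parts (1) and (2) of that lemma, $\sL(1-1_{X_C})$ and $\sL(1-z_C^P)$ both vanish on the projection $1_{X_C}z_C^Pz_C^Q$. So $\psi^C\sL(1_{X_C}z_C^P)\ge x$. By the choice of $\sL$, we also have $\psi^C\sL(1_{X_C})\le x_Q$. Therefore
\begin{equation}\label{eq:two}
\psi^C\sL\big(1_{X_C}(1-z_C^P)\big)\le x_Q-x.
\end{equation}

The functional $\psi^{X_I}\sL$ is supported on $\overline{X_I}$. Each block of a point of $\overline{X_I}$ lies in a unique block of $I$. It follows that
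\[\psi_P(1_{X_{C'}}\,\cdot)=\sum_{C\supset C'}\psi^C\sL(1_{X_{C'}}\,\cdot).\]
When $C$ is broken into smaller blocks, their weights add up to at most $3^{|C|-1}$. So on $\overline{X_C}$ we have
\[\sum_{C'\subset C}3^{|C'|}1_{X_{C'}}\le3^{|C|-1}(1+2\cdot1_{X_C}).\]
Moreover $1-z^P_{C'}\le1-z_C^P$, by Lemma \ref{lem:dich}(4). With \eqref{eq:one} and \eqref{eq:two}, this shows that $C$ contributes at most
\[3^{|C|-1}(w-x_P+2x_Q-2x)\]
to $c_P$. Adding the symmetric bound, the contribution of $C$ to $c_P+c_Q$ is at most
\[3^{|C|}(w-x)-3^{|C|-1}(w-x_P-x_Q+x).\]
Here $w-x\le\psi^C(1-z_C^M)$. The last bracket equals $\psi^C((1-z_C^P)(1-z_C^Q))$, and $|C|\ge2$. Summing over $C$ completes the proof.
\end{proof}

\begin{thrm}\label{thm:key}
We have $\Delta(P)\prec_{M\ot M}M\ot P$.
\end{thrm}
\begin{proof}
Choose a model $(\theta,\psi)$ whose cost exceeds the infimum over all models by less than $3$. By Lemma \ref{lem:pull} and Proposition \ref{prop:descent}, its pullback satisfies
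\begin{equation}\label{eq:beta}
\beta(\theta',\psi')<1.
\end{equation}
Below, $\cN'$, $\cD'$, $z_C^P$ and $z_C^Q$ refer to the pullback, and we identify $M$ with $\theta'(M)\subset\cN'$.

A channel $\sT$ over $M$ with coefficients $b_i$ defines a probability measure on $\Gamma$, namely $\mu_\sT(g)=\sum_i|\hat b_i(g)|^2$. For $\eta\in\cN_*$ and a bounded Borel function $f$ on $\overline H{}^m$,
\begin{equation}\label{eq:classical}
(\tau\otimes\eta)\sT(f)=\sum_g\mu_\sT(g)\,\eta\big(\theta(u_g)^*f\theta(u_g)\big).
\end{equation}
So the escaping mass of a functional $\tau\otimes\eta$ depends only on the measures $\mu_{\sT_n}$.

Assume that the theorem is false. Then there are $v_n\in\cU(P)$ such that
\begin{equation}\label{eq:nonint}
\sum_g|\hat v_n(g)|^2\,\|E_P(u_gy)\|_2^2=\|E_{M\ot P}(\Delta(v_n)(1\otimes y))\|_2^2\to0\qquad(y\in M).
\end{equation}
Let $(a_i)\subset P$ be an orthonormal basis of $L^2(P)$, and put $b_{g,i}=E_Q(a_i^*u_g)$. Since $u_g$ is a unitary of $P\ot Q$, we have $\sum_ib_{g,i}^*b_{g,i}=\sum_ib_{g,i}b_{g,i}^*=1$. Define channels
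\[\sT_n(y)=\sum_g|\hat v_n(g)|^2\,u_g^*yu_g,\qquad
\sS_n(y)=\sum_g|\hat v_n(g)|^2\sum_ib_{g,i}^*\,y\,b_{g,i}.\]
The $\sS_n$ are channels over $Q$. Let $\sL$ be their limit map, and put
\[d_C=1_{X_C}\sL(1-1_{X_C}).\]
We will obtain incompatible bounds for $\sum_C\psi'(d_C)$.

\medskip\noindent\emph{Step 1: $\sum_C\psi'(d_C)\ge1$.}
For $h\in\Gamma$ we have
\[\sum_i|\hat b_{g,i}(h)|^2=\|E_P(u_gE_Q(u_h^*))\|_2^2.\]
So $\mu_{\sS_n}\to0$ pointwise, by \eqref{eq:nonint}. By \eqref{eq:classical} and Lemma \ref{lem:proper}, the functional $(\psi')^{X_I}\sL$ is supported on $\overline{X_I}\setminus X_I$ for every $I$. Each point of that set lies outside $X_C$ for some block $C$ of $I$. Summing over $I$ proves the claim.

\medskip
Now fix $C$. Put $z=1_{X_C}z_C^P$ and $\varphi=\psi'(z\cdot z)$. By Lemma \ref{lem:dich}(4), $z$ lies in $\cD'$. It also commutes with $M$. Hence $\varphi|_{\cD'}$ is $M$-central.

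\medskip\noindent\emph{Step 2: $\esc_{X_C}(\varphi;\sT_\bullet)=0$.}
The image of $z$ in $M\ot\cN$ lies in $M\ot\cD$. Write it as $\sum_hu_h\otimes z_h$, with $z_h\in\cD$. It commutes with every $u_g\otimes\theta(u_g)$, so
\[z_{ghg^{-1}}=\theta(u_g)z_h\theta(u_g)^*.\]
By (M1), the summable function $h\mapsto\psi(z_h^*z_h)$ is constant on conjugacy classes. As $\Gamma$ is icc, it vanishes for $h\ne1$. Thus
\[\varphi=\tau\otimes\psi(z_1\cdot z_1).\]

By Lemma \ref{lem:dich}(1), $\varphi$ has no escaping mass along $\Ad v_n^*$. The channels $\Ad v_n^*$ and $\sT_n$ define the same measure on $\Gamma$. So the claim follows from \eqref{eq:classical}.

\medskip\noindent\emph{Step 3: $\varphi(d_C)=0$.}
Let $E$ be the expectation of Lemma \ref{lem:central}(2) from $z\cN'_Cz$ onto the relative commutant of $P$. Put $\rho=\varphi E$. The map $E$ commutes with $\sS_n$. Also $E\sT_n(y)=\sS_n(y)$ for $y$ in the range of $E$, because $E$ acts as $\tau\otimes\mathrm{id}$ on the algebra generated by $P$ and that range.

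Let $y_j=E(z(1-\chi_j)z)$. These elements decrease to $0$, and
\begin{equation}\label{eq:twirl}
\rho\sS_n(1-\chi_j)=\varphi\sS_n(y_j)=\rho\sT_n(y_j).
\end{equation}

Let $\varepsilon>0$. By Lemma \ref{lem:central}(2) and Mazur's theorem, there is a convex combination $\mathsf A$ of maps $\Ad v$, $v\in\cU(P)$, with $\|\rho-\varphi\mathsf A\|<\varepsilon$ on $z\cN_C'z$. The functional $\varphi\mathsf A$ agrees with $\varphi$ on $\cD'$. So it is $M$-tame, and by Step 2 it has no escaping mass along $(\sT_n)$.

Apply Lemma \ref{lem:UI} to $\varphi\mathsf A$ and the constant sequence $y_j$. For large $j$ we get $\lim_\omega\varphi\mathsf A\sT_n(y_j)\le\varepsilon$, and hence $\lim_\omega\rho\sT_n(y_j)\le2\varepsilon$. By \eqref{eq:twirl} and \eqref{eq:esc}, it follows that $\rho(zd_Cz)=0$.

Finally, $d_C\in\cN'_C$ commutes with $P$, by Lemma \ref{lem:limit}. So $E$ fixes $zd_Cz$, and $\varphi(d_C)=\rho(zd_Cz)=0$.

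\medskip\noindent\emph{Step 4: conclusion.}
Let $\xi$ be a vector representing $\psi'$. Step 3 says that $d_Cz_C^P\xi=0$. The $\sS_n$ are channels over $Q$, so Lemma \ref{lem:dich}(1) gives $d_Cz_C^Q=0$.

Put $f=(1-z_C^P)(1-z_C^Q)$. Then $1-f=z_C^P+z_C^Q(1-z_C^P)$, so $d_C(1-f)\xi=0$. Therefore
\[\psi'(d_C)=\psi'(fd_Cf)\le\psi'(1_{X_C}f).\]
Summing over $C$ and using Step 1, we find $\beta(\theta',\psi')\ge1$. This contradicts \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Combine Theorem \ref{thm:key} with Proposition \ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The adjoint representation realizes $\Gamma$ as a discrete subgroup of $GL(\mathfrak g)$. A non-trivial normal subgroup of $\Gamma$ is Zariski dense, since $G$ is simple with trivial center. Such a subgroup is non-amenable by the Tits alternative, and it has trivial centralizer. So $\Gamma$ belongs to $\cL$ and is directly indecomposable. Apply Theorem \ref{A}.
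\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Non-trivial direct factors of $\Gamma$ belong to $\cL$. Since $\Gamma$ has trivial center, each direct factor is the centralizer of its complement. Chains of centralizers have bounded length, so $\Gamma$ is a finite product of non-trivial indecomposable groups $\Gamma_i$. Each $L(\Gamma_i)$ is prime by Theorem \ref{A}.

Suppose that $\Gamma=A\times B$. Every centralizer in $\Gamma$ is the product of its intersections with $A$ and $B$. In particular $\Gamma_i=(\Gamma_i\cap A)\times(\Gamma_i\cap B)$, so $\Gamma_i$ lies in $A$ or in $B$. Thus every direct factor of $\Gamma$ is a product of some of the $\Gamma_i$. The assertion now follows from Theorem \ref{A} by induction on $r$.
\end{proof}

\section{Closing remarks}

The local fields enter the argument in two essential ways. They provide the fiber measures of Lemma \ref{lem:dom}, and discreteness in a finite product provides the nuclearity behind Lemma \ref{lem:amen}. A finitely generated linear group over a field such as $\mathbb Q(t)$ need not come with such an embedding, and our proof does not cover all of these groups. Does Theorem \ref{A} hold for every linear group with trivial amenable radical?

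\begin{thebibliography}{CdSS17}
\bibitem[BQ16]{BQ16} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.
\bibitem[BC15]{BC15} R. Boutonnet and A. Carderi, Maximal amenable von Neumann subalgebras arising from maximal amenable subgroups, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem[BIP21]{BIP21} R. Boutonnet, A. Ioana and J. Peterson, Properly proximal groups and their von Neumann algebras, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).
\bibitem[CdSS15]{CdSS15} I. Chifan, R. de Santiago and T. Sinclair, W$^*$-rigidity for the von Neumann algebras of products of hyperbolic groups, \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem[CdSS17]{CdSS17} I. Chifan, R. de Santiago and W. Sucpikarnon, Tensor product decompositions of II$_1$ factors arising from extensions of amalgamated free product groups, arXiv:1710.05019.
\bibitem[CKP14]{CKP14} I. Chifan, Y. Kida and S. Pant, Primeness results for von Neumann algebras associated with surface braid groups, \emph{Int. Math. Res. Not.} (2016); arXiv:1412.8025.
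\bibitem[CTY26]{CTY26} I. Chifan, K. Toyosawa and Z. Yang, Relative biexactness for relative hyperbolic groups and some applications, arXiv:2608.23991.
\bibitem[DCP83]{DCP83} C. De Concini and C. Procesi, Complete symmetric varieties, in \emph{Invariant theory}, Lecture Notes in Math. 996, Springer, 1983.
\bibitem[dSP18]{dSP18} R. de Santiago and S. Pant, Classification of tensor decompositions of II$_1$ factors associated with poly-hyperbolic groups, arXiv preprint, 2018.
\bibitem[DKEP23]{DKEP23} C. Ding, S. Kunnawalkam Elayavalli and J. Peterson, Properly proximal von Neumann algebras, \emph{Duke Math. J.} 172 (2023).
\bibitem[DHI16]{DHI16} D. Drimbe, D. Hoff and A. Ioana, Prime II$_1$ factors arising from irreducible lattices in products of rank one simple Lie groups, \emph{J. Reine Angew. Math.} 757 (2019); arXiv:1611.02209.
\bibitem[Fu63]{Fu63} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963).
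\bibitem[Ge98]{Ge98} L. Ge, Applications of free entropy to finite von Neumann algebras II, \emph{Ann. of Math.} 147 (1998).
\bibitem[Gr78]{Gr78} P. Green, The local structure of twisted covariance algebras, \emph{Acta Math.} 140 (1978).
\bibitem[Io11]{Io11} A. Ioana, Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem[IM19]{IM19} Y. Isono and A. Marrakchi, Tensor product decompositions and rigidity of full factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem[KS66]{KS66} I. Kov\'acs and J. Sz\H{u}cs, Ergodic type theorems in von Neumann algebras, \emph{Acta Sci. Math. (Szeged)} 27 (1966).
\bibitem[OAI26]{OAI26} OpenAI, Arithmeticity of twisted finite correspondences for lattices over local fields, preprint, 2026, github.com/openai/math.
\bibitem[Oz04]{Oz04} N. Ozawa, Solid von Neumann algebras, \emph{Acta Math.} 192 (2004).
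\bibitem[OP04]{OP04} N. Ozawa and S. Popa, Some prime factorization results for type II$_1$ factors, \emph{Invent. Math.} 156 (2004).
\bibitem[Pe09]{Pe09} J. Peterson, $L^2$-rigidity in von Neumann algebras, \emph{Invent. Math.} 175 (2009).
\bibitem[Po83]{Po83} S. Popa, Orthogonal pairs of $*$-subalgebras in finite von Neumann algebras, \emph{J. Operator Theory} 9 (1983).
\bibitem[Po06]{Po06} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups I, \emph{Invent. Math.} 165 (2006).
\bibitem[Ra72]{Ra72} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[Va08]{Va08} S. Vaes, Explicit computations of all finite index bimodules for a family of II$_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).
\end{thebibliography}
\end{document}
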